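\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\sk}{\mathrm{sk}}
\newcommand{\SK}{\mathrm{SK}}

\title{Labelings without Embeddings:\\ On Succinct Representations of $\ell_p$ Distances for $p>2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Johnson--Lindenstrauss lemma gives Euclidean point sets short distance labels, small distance oracles and fast nearest neighbor search, all with distortion $1+\eps$. No comparable dimension reduction is known in $\ell_p$ for $p>2$, where oblivious sketches need size polynomial in the dimension. We show that all three consequences nevertheless hold for every fixed $p\in(2,\infty)$.

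First, every $n$-point subset of $\ell_p$ has a distance labeling with distortion $1+\eps$ and label size $\eps^{-p}(\log n)^{p/2+O(1)}$. The bound can be prioritized, so that the $j$-th point pays $\log j$ in place of $\log n$. This answers a question of Filtser, Gottlieb and Krauthgamer up to the power of the logarithm. Second, the whole metric can be stored in $O(\eps^{-p}n\log n)$ bits, as an oracle with polylogarithmic query time, and this size is optimal in both $n$ and $\eps$. Third, $(1+\eps)$-approximate nearest neighbors in $\ell_p^d$ can be found in time polynomial in $d$, $\log n$ and $1/\eps$, using space $n^{O(\eps^{-p})}d^{O(1)}$.

The three results rest on one nonlinear sketch. It estimates the norm of a sum of vectors from separate sketches of the summands, and the length of each sketch depends only on the accuracy and on how much cancellation it must withstand.
\end{abstract}
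{\bf MSC classification codes:} 46B85, 30L05, 68P05, 68P30, 68R12

\section{Introduction}
The distances among $n$ points can often be recorded, approximately, in far less space than a table of all pairs. In a \emph{distance labeling} of a metric space $(X,d)$ the record is spread over the points. Each $x\in X$ receives a string $l(x)$, and a decoder $\mathcal A$ that has no other access to $X$ must estimate a distance from two strings. The labeling has \emph{distortion} $t$ if
\[
\forall x,y\in X,\qquad d(x,y)\le \mathcal A(l(x),l(y))\le t\cdot d(x,y).
\]
Its \emph{label size} is the length of the longest string, counted in words of $\Theta(\log n)$ bits.

For general metrics, constant distortion forces labels of size $n^{\Omega(1)}$, and distortion below $3$ forces $\Omega(n)$ bits \cite{GPPR04,TZ05}. The same is true in $\ell_\infty$, which contains every finite metric. In $\ell_2$, the Johnson--Lindenstrauss lemma \cite{JL84} gives distortion $1+\eps$ with label size $O(\eps^{-2}\log n)$. In their comparison of labelings with embeddings, Filtser, Gottlieb and Krauthgamer \cite{FGK} extended this bound to $\ell_p$ for $p\in[1,2]$. They also made it \emph{prioritized} in the sense of \cite{EFN18}: for any ordering $x_1,\dots,x_n$ of the points, the label of $x_j$ has size $O(\eps^{-2}\log j)$. The range $p>2$ is the second of their open questions.

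\begin{question}\label{q:labels}
Fix $p\in(2,\infty)$. What label size is needed for distortion $1+\eps$ on $n$-point subsets of $\ell_p$? In particular, is it polylogarithmic in $n$?
\end{question}

There is a natural reason to doubt it. Labels for $p\le2$ can be produced by applying one random map to all points, without looking at the data. For $p>2$, such an oblivious sketch of $\ell_p^d$ needs $\Omega(d^{1-2/p})$ bits, even for constant distortion and constant success probability \cite{SS02,BJKS04}. Short labels, if they exist, have to be tailored to the point set.

\paragraph{Centralized representations.}
A \emph{distance oracle} is a single string from which every distance can be estimated. Indyk and Wagner \cite{IW22} showed that for $p\in[1,2]$ the optimal length at distortion $1+\eps$ is $\Theta(\eps^{-2}n\log n)$ bits. For $p>2$ their upper bound grows linearly with the dimension.

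\begin{question}\label{q:oracle}
How many bits are needed to store an $n$-point $\ell_p$ metric with distortion $1+\eps$?
\end{question}

In \emph{nearest neighbor search} one of the two points is not known in advance. For $p\le 2$, approximation $1+\eps$ is possible with polynomial space and query time polynomial in $d$ and $\log n$ \cite{IM98,KOR00}. For $p>2$, the approximation factors that we know of in this regime grow with $p$ \cite{BG19,KPS25}.

\begin{question}\label{q:ann}
Does $\ell_p^d$ admit $(1+\eps)$-approximate nearest neighbor search with polynomial space and query time $(d\log n)^{O(1)}$, for every fixed $\eps>0$ and $p<\infty$?
\end{question}

\subsection{Results: Old and New}
Throughout, $p\in(2,\infty)$ is fixed and hidden constants may depend on $p$. Table~\ref{tab:results} sets our bounds beside their counterparts for $p\le2$.

\begin{table}[t]
\centering\small
\renewcommand{\arraystretch}{1.25}
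\begin{tabular}{|ll|lr|lr|}
\hline
& & \multicolumn{2}{c|}{$p\in[1,2]$ (known)} & \multicolumn{2}{c|}{$p\in(2,\infty)$ (new)}\\ \hline
1.& Label size (words) & $O(\eps^{-2}\log n)$ & \cite{JL84,FGK} & $\eps^{-p}\cdot\tilde O(\log^{p/2+2}n)$ & Thm.~\ref{thm:labels}\\ \hline
2.& Prioritized label size & $O(\eps^{-2}\log j)$ & \cite{FGK} & $\eps^{-p}\cdot\tilde O(\log^{p/2+2}j)$ & Thm.~\ref{thm:labels}\\ \hline
3.& Oracle size (bits) & $\Theta(\eps^{-2}n\log n)$ & \cite{IW22} & $\Theta(\eps^{-p}n\log n)$ & Thms.~\ref{thm:oracle}, \ref{thm:lower}\\ \hline
4.& Nearest neighbor space & $n^{O(\eps^{-2})}d^{O(1)}$ & \cite{IM98,KOR00} & $n^{O(\eps^{-p})}d^{O(1)}$ & Thm.~\ref{thm:ann}\\ \hline
\end{tabular}
\caption{\small\it Representations of $n$ points in $\ell_p$ with distortion $1+\eps$. Lines 1--2 concern Question~\ref{q:labels}, line 3 concerns Question~\ref{q:oracle}, and line 4 concerns Question~\ref{q:ann}. Here $\tilde O(g)$ means $g\cdot\log^{O(1)}g$.}
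\label{tab:results}
\end{table}

\paragraph{Distance Labelings.}
Krauthgamer and Petruschka \cite{KP25} derived short labels for $\ell_p$ from random partitions, with distortion a power of $\log n$. The optimal partitions of \cite{KPS25,NR25} bring that distortion to $O(\sqrt{\log n})$. We are not aware of an earlier polylogarithmic label size for any $p>2$ and any constant distortion.

Theorem~\ref{thm:labels} achieves distortion $1+\eps$ with prioritized label size $O(\eps^{-p}\log^{p/2+2}j\cdot\log\log j)$. The factor $\eps^{-p}$ is necessary by Theorem~\ref{thm:lower}. Embedding $n$ points of $\ell_p$ into $\ell_\infty$ with distortion below $\sqrt2$ may require $\Omega(n)$ coordinates \cite{FGK}. Hence the exponential gap between labelings and $\ell_\infty$-embeddings, found in \cite{FGK} for $p\le2$, occurs for every finite $p$.

We do not determine the best power of $\log n$. Proposition~\ref{prop:pir} points to a difficulty: labels of $\log^c n$ bits with $1\le c<p/6$ would give two-server private information retrieval below the cube-root bound of \cite{CGKS98}. To our knowledge, that bound has been beaten only by means of matching vector families \cite{DG16}.

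\paragraph{Distance Oracles.}
For Question~\ref{q:oracle} our answer is tight. Theorem~\ref{thm:oracle} gives an oracle of $O(\eps^{-p}n\log n)$ bits, that is, $O(\eps^{-p})$ words per point, with query time $\eps^{-p}\log^{O(1)}n$. Theorem~\ref{thm:lower} gives a matching lower bound for $n^{-1/(2p)}\le\eps\le1/(4p)$, regardless of query time. For fixed $\eps$, then, an $n$-point $\ell_p$ metric carries at most a constant times as much information as a Euclidean one.

\paragraph{Nearest Neighbor Search.}
Bartal and Gottlieb \cite{BG19} obtained approximation $2^{O(p)}$ with polynomial space and query time $(d\log n)^{O(1)}$, and Krauthgamer, Petruschka and Sapir \cite{KPS25} reduced the factor to a polynomial in $p$. Theorem~\ref{thm:ann} reduces it to $1+\eps$, which answers Question~\ref{q:ann} affirmatively.

\paragraph{Sketches for Sums.}
The hard instances for oblivious sketching are pairs of long vectors with a short difference. Our main tool, Theorem~\ref{thm:sum}, says that such cancellation is the only obstacle. A summand that is up to $R$ times longer than the sum can be sketched in $O((R/\eps)^p\log R)$ bits, in any dimension. Moreover, \emph{different summands may use different values of $R$}.

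We adapt to the data by writing $x-y$ as a sum of stored difference vectors. For labels we use two summands, $x-h$ and $h-y$, where $h$ is a point known to both $x$ and $y$. For oracles we use a longer path through a hierarchy of random samples. Its edges grow geometrically in length, and so do their sketches, but the number of edges stored at each level of the hierarchy shrinks faster.

\subsection{Related Work}
Our sketch starts by rescaling the coordinates with exponential random variables. This is Andoni's max-stability method \cite{And17}, a form of precision sampling \cite{AKO11}. The closest earlier use that we know of is by Bao et al.~\cite{BBMWWZ25}, who record the large rescaled coordinates of a centered vector in order to sketch $\ell_p$ with small \emph{average} distortion. They apply this to nearest neighbor search with query time a small power of $n$, improving on \cite{ANNRW18}. The dependence $\eps^{-p}$ also appears in the work of Andoni, B{\l}asiok and Filtser \cite{ABF23} on estimating inner products.

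To reach $\eps^{-p}$ rather than $\eps^{-p-2}$ we use the multilevel Monte Carlo method of Heinrich and Giles \cite{Hei01,Gil08}. The hierarchy in our oracle is that of Thorup and Zwick \cite{TZ05,TZ06}, and our labels use Cohen's least-element lists \cite{Coh97}. The lower bound adapts the Euclidean instance of \cite{LN17,IW22}.

\subsection{Preliminaries}
We write $\|\cdot\|$ for the $\ell_p$ norm, $\log$ for the binary logarithm, and $(1\pm\eps)a$ for a number in $[(1-\eps)a,(1+\eps)a]$. An estimate of this kind gives distortion $1+O(\eps)$ after division by $1-\eps$, so it suffices to produce such estimates. We assume $n\ge4$, and that decoders know $p$, $\eps$ and $n$. Running times count arithmetic operations.

Every finite subset of $\ell_p$ is isometric to a subset of $\ell_p^d$ for some finite $d$ \cite{Bal90}, so we work in $\ell_p^d$. The \emph{scale} of a vector $u$ is $\lfloor\log\|u\|\rfloor$, or $-\infty$ if $u=0$. We assume that the scale of the difference of two input points fits in one word. After rescaling, this holds whenever the ratio $\Phi$ of the largest to the smallest distance is at most $2^{n^{O(1)}}$. For larger $\Phi$, each stored vector costs $O(\log\log\Phi)$ more bits.

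We use two results on the geometry of $\ell_p$.

\begin{theorem}[\cite{KPS25,NR25}]\label{thm:partition}
For every $N$-point set $S\subset\ell_p$ with $N\ge2$ and every $D>0$, there is a random partition of $S$ into clusters of diameter at most $D$ that separates each pair $x,y$ with probability at most $\beta\|x-y\|/D$, where $\beta=O(\sqrt{\log N})$.
\end{theorem}

\begin{theorem}[\cite{BG19}]\label{thm:BG}
There is a constant $c=c(p)$ such that every $n$-point set $X\subset\ell_p^d$ has a randomized data structure with space and preprocessing time $(dn)^{O(1)}$ and query time $(d\log n)^{O(1)}$ that, for each query $y$, returns with probability at least $9/10$ a point $h\in X$ with $\|y-h\|\le c\cdot\min_{x\in X}\|y-x\|$.
\end{theorem}

The bound $\beta=O(\log N)$ for general metrics \cite{Bar96} could replace Theorem~\ref{thm:partition}. The only effect would be a label size with $\log^{p+2}$ in place of $\log^{p/2+2}$. Theorem~\ref{thm:BG} is used only in Section~\ref{sec:ann}.

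\section{Sketches for Sums}
This section constructs the sketch used in the rest of the paper. Let $z=u_1+\dots+u_m\ne0$. We call integers $R_1\le\dots\le R_m$ \emph{admissible} for this sum if
\begin{equation}\label{eq:admissible}
R_j\ \ge\ 4^j\cdot\max\left\{1,\frac{\|u_j\|}{\|z\|}\right\}\qquad\text{for } j=1,\dots,m.
\end{equation}

\begin{theorem}\label{thm:sum}
For every $\eps\in(0,1)$ there are jointly distributed random maps $\sk_R:\ell_p^d\to\{0,1\}^*$, one for each integer $R\ge4$, and a deterministic decoder, with the following properties.
\begin{enumerate}
\item[(1)] Size: For every $u$, the expected length of $\sk_R(u)$ is $O((R/\eps)^p\log R)$ bits.
\item[(2)] Accuracy: Let $R_1,\dots,R_m$ be admissible for $z=u_1+\dots+u_m$. Given $R_j$, the scale of $u_j$, and $\sk_{R_j}(u_j)$ for every $j$, the decoder outputs $(1\pm\eps)\|z\|$ with probability at least $4/5$.
\item[(3)] Time: Apart from writing and reading the strings, computing $\sk_R(u)$ takes time $O(\eps^{-p}(d+R^{5p}))$, and decoding takes time $O(\eps^{-p}\sum_jR_j^{5p})$.
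\end{enumerate}
\end{theorem}

Here is the idea. After a random rescaling of the coordinates, $\|z\|$ can be estimated from the largest coordinate of $z$, and each summand has few coordinates large enough to matter. We cannot afford to name these coordinates, so we hash them into buckets and keep one number per bucket. Long summands need many buckets, while short ones can pay only for few. We therefore use nested buckets, and add the summands starting from the one with the most buckets. As the long summands cancel, the partial sum loses its large coordinates, and buckets can be merged safely. The number kept for a bucket is made of its extreme entries. Their sum would not do, since for $p>2$ the small coordinates together could swamp the large one.

\subsection{A Single Experiment}
An \emph{experiment} draws, independently for all $i\in[d]$, an exponential variable $\xi_i$ of mean $1$ and a uniform position $\theta_i\in[0,1)$. For a vector $v$ put $\tilde v_i=v_i\,\xi_i^{-1/p}$. For every $t>0$,
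\begin{equation}\label{eq:tails}
\Pr\big[|\tilde v_i|\ge t\big]=1-e^{-|v_i|^p/t^p}\le\frac{|v_i|^p}{t^p},
\qquad
\Pr\big[\|\tilde v\|_\infty\le t\big]=e^{-\|v\|^p/t^p}.
\end{equation}
For a finite, possibly empty, list $a=(a_1,\dots,a_k)$ of reals, define
\[
\mu(a)=\max\{0,a_1,\dots,a_k\}+\min\{0,a_1,\dots,a_k\}.
\]
Then $|\mu(a)|\le\|a\|_\infty$ and $|\mu(a)-\mu(a')|\le2\|a-a'\|_\infty$. If all entries other than $a_i$ are zero, then $\mu(a)=a_i$. For an interval $I\subseteq[0,1)$, write
\[
v(I)=\mu\big((\tilde v_i)_{i:\,\theta_i\in I}\big).
\]

\paragraph{Tables.}
Let $\delta\in(0,1]$, and let $B(R,\delta)$ be the least power of two that is at least $(R^5/\delta)^p$. Split $[0,1)$ into $B(R,\delta)$ equal intervals. For a vector $u\neq0$ of scale $s$, set $q=2^s\delta/R$. The \emph{$(R,\delta)$-table} of $u$ lists, for each interval $I$, the number $u(I)/q$ rounded toward zero to an integer. The table of the zero vector is all zeros. From the table and the scale one obtains numbers $\hat u(I)$ with
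\begin{equation}\label{eq:round}
|\hat u(I)-u(I)|\le\delta\|u\|/R.
\end{equation}

\begin{lemma}\label{lem:size}
The $(R,\delta)$-table of any vector has a self-delimiting encoding of expected length $O((R/\delta)^p\log R)$ bits.
\end{lemma}
\begin{proof}
Let $S$ be the sum of the absolute values of the entries. For $u\ne0$ we have $S\le\sum_i\lfloor|\tilde u_i|/q\rfloor$ and $q>\delta\|u\|/(2R)$. By \eqref{eq:tails},
\[
\E S\le\sum_{k\ge1}\sum_i\Pr\big[|\tilde u_i|\ge kq\big]\le\sum_{k\ge1}\Big(\frac{\|u\|}{kq}\Big)^p=O((R/\delta)^p).
\]
Cut the table into $O((R/\delta)^p)$ blocks of $O(R^{4p})$ entries each. For each block, write the sign and the position within the block of every nonzero entry, repeated as many times as its absolute value, and then write an end marker. This takes $O((R/\delta)^p+S\log R)$ bits.
\end{proof}

\paragraph{Combining tables.}
Fix a sum $z=u_1+\dots+u_m$ with admissible $R_1,\dots,R_m$, and suppose we have the $(R_j,\delta)$-table of each $u_j$, all from the same experiment. Let $B_j=B(R_j,\delta)$, and call the intervals of the $j$-th table \emph{$j$-intervals}. Since $B_1\le\dots\le B_m$ are powers of two, each $j$-interval is a union of $(j+1)$-intervals, which we call its \emph{children}. The decoder sets $\hat z_m(I)=\hat u_m(I)$ for each $m$-interval. For $j=m-1,\dots,1$ and each $j$-interval $I$, it sets
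\[
\hat z_j(I)=\hat u_j(I)+\mu\big((\hat z_{j+1}(I'))_{I'\text{ a child of }I}\big).
\]
The outcome is $W_\delta=\max_I|\hat z_1(I)|$, where $I$ ranges over the $1$-intervals.

We compare $W_\delta$ with $Y=\|\tilde z\|_\infty$. The analysis uses the tables only through \eqref{eq:round}, which is homogeneous, so in the rest of this subsection we normalize $\|z\|=1$.

Let $z_j=u_j+\dots+u_m$ and $z_{m+1}=0$. Let $g_j=|u_j|+|z_{j+1}|$, with absolute values taken coordinatewise. This vector dominates $|u_j|$, $|z_{j+1}|$ and $|z_j|$ in every coordinate. Since $z_{j+1}=z-u_1-\dots-u_j$, admissibility gives
\begin{equation}\label{eq:g}
\|g_j\|\le\|u_j\|+1+\sum_{k\le j}\|u_k\|\le\frac{R_j}4+\frac{R_j}4+\frac{R_j}3\le R_j.
\end{equation}
For a $j$-interval $I$, let $s_j(I)$ be the second largest of the numbers $(\tilde g_j)_i$ with $\theta_i\in I$, or $0$ if there are fewer than two. For a $1$-interval $I$, define
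\[
\sigma(I)=\max\big\{4^js_j(I'):\ 1\le j\le m,\ I'\subseteq I\text{ is a $j$-interval}\big\},
\qquad
Y(I)=\max_{i:\,\theta_i\in I}|\tilde z_i|,
\]
where an empty maximum is $0$. Thus $\sigma(I)$ measures the worst collision inside $I$.

\begin{lemma}\label{lem:error}
Every $1$-interval $I$ satisfies $\big|\,|\hat z_1(I)|-Y(I)\big|\le\delta+5\sigma(I)$.
\end{lemma}
\begin{proof}
We first claim that for $j<m$ and every $j$-interval $J$,
\begin{equation}\label{eq:additive}
\Big|z_j(J)-u_j(J)-\mu\big((z_{j+1}(J'))_{J'\text{ a child of }J}\big)\Big|\le8s_j(J).
\end{equation}
Among the coordinates with position in $J$, keep one that maximizes $\tilde g_j$, and replace the others by zero in $u_j$, $z_{j+1}$ and $z_j$. The left side of \eqref{eq:additive} becomes $0$, because $z_j=u_j+z_{j+1}$. Each rescaled coordinate has moved by at most $s_j(J)$. The three terms have therefore moved by at most $2s_j(J)$, $2s_j(J)$ and $4s_j(J)$, which proves the claim.

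Let $e_j$ be the maximum of $|\hat z_j(J)-z_j(J)|$ over the $j$-intervals $J\subseteq I$. By \eqref{eq:admissible} and \eqref{eq:round}, the rounding error in the $j$-th table is at most $4^{-j}\delta$. Hence $e_m\le4^{-m}\delta$, and \eqref{eq:additive} gives $e_j\le4^{-j}(\delta+8\sigma(I))+2e_{j+1}$ for $j<m$. It follows that
\[
e_1\le(\delta+8\sigma(I))\sum_{j\ge1}2^{j-1}4^{-j}=\frac\delta2+4\sigma(I).
\]
Finally, $z_1=z$, and $|z(I)|$ differs from $Y(I)$ by at most the second largest $|\tilde z_i|$ with $\theta_i\in I$. That number is at most $s_1(I)\le\sigma(I)$.
\end{proof}

Call a $1$-interval \emph{heavy} if $Y(I)\ge1/8$. Let $\sigma_{\rm all}$ be the maximum of $\sigma(I)$ over all $1$-intervals, and $\sigma_{\rm heavy}$ the maximum over the heavy ones. The first may be of order $\sqrt\delta$. The second is of order $\delta$, and this is what determines the accuracy.

\begin{lemma}\label{lem:collisions}
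For every $t\ge\delta$,
\[
\Pr[\sigma_{\rm all}\ge t]\le\delta^p/t^{2p}
\qquad\text{and}\qquad
\Pr[\sigma_{\rm heavy}\ge t]\le2\cdot8^p(\delta/t)^p.
\]
\end{lemma}
\begin{proof}
Call a coordinate $i$ \emph{$j$-large} if $(\tilde g_j)_i\ge4^{-j}t$. By \eqref{eq:tails}, \eqref{eq:g} and $4^j\le R_j$, the expected number of $j$-large coordinates is at most $A_j=(R_j^2/t)^p$. Note also that $\sum_jR_j^{-p}\le1$.

If $\sigma_{\rm all}\ge t$, then for some $j$ two distinct $j$-large coordinates share a $j$-interval. By independence and a union bound, this has probability at most
\[
\sum_j\frac{A_j^2}{B_j}\le\frac{\delta^p}{t^{2p}}\sum_jR_j^{-p}\le\frac{\delta^p}{t^{2p}}.
\]
If $\sigma_{\rm heavy}\ge t$, then there is such a pair whose $1$-interval contains a coordinate $i$ with $|\tilde z_i|\ge1/8$. The expected number of coordinates with $|\tilde z_i|\ge1/8$ is at most $8^p$. Either $i$ belongs to the pair, so that it shares its $j$-interval with a different $j$-large coordinate, or the three coordinates are distinct. A union bound over the two cases gives probability at most
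\[
8^p\sum_j\Big(\frac{A_j}{B_j}+\frac{A_j^2}{B_jB_1}\Big)\le8^p\Big(\frac{\delta^p}{t^p}+\frac{\delta^{2p}}{t^{2p}}\Big)\le2\cdot8^p(\delta/t)^p.\qedhere
\]
\end{proof}

For $\lambda>0$ define the clipping function $\phi_\lambda(w)=\min\{2,\max\{1,w/\lambda\}\}$.

\begin{lemma}\label{lem:experiment}
(a) There is a constant $\delta_0\in(0,1]$ such that $W_{\delta_0}\in[\frac14,7]$ with probability at least $9/10$.

(b) For all $\lambda\ge\frac14$ and $\delta\in(0,1]$, we have $\E\big(\phi_\lambda(W_\delta)-\phi_\lambda(Y)\big)^2=O(\delta^2)$.
\end{lemma}
\begin{proof}
Part (b) is trivial for $\delta>1/80$, so assume $\delta\le1/80$. Let $\mathcal G$ be the event $\sigma_{\rm all}<1/80$. By Lemma~\ref{lem:collisions} it fails with probability $O(\delta^p)$. On $\mathcal G$, the error in Lemma~\ref{lem:error} is at most $1/8$ for every interval, and so $|W_\delta-Y|\le1/8$. By \eqref{eq:tails}, $Y\in[\frac12,6]$ with probability at least $1-e^{-4}-\frac1{36}>0.95$. This proves (a).

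For (b), observe that $\phi_\lambda(W_\delta)=\max_I\phi_\lambda(|\hat z_1(I)|)$ and $\phi_\lambda(Y)=\max_I\phi_\lambda(Y(I))$. On $\mathcal G$, an interval that is not heavy has $Y(I),|\hat z_1(I)|\le\frac14\le\lambda$, and $\phi_\lambda$ maps both numbers to $1$. As $\phi_\lambda$ is $4$-Lipschitz, Lemma~\ref{lem:error} shows that on $\mathcal G$,
\[
|\phi_\lambda(W_\delta)-\phi_\lambda(Y)|\le4(\delta+5\sigma_{\rm heavy}).
\]
Outside $\mathcal G$ the difference is at most $1$. Since $p>2$, Lemma~\ref{lem:collisions} gives
\[
\E\,\sigma_{\rm heavy}^2\le\delta^2+\int_\delta^\infty2t\cdot2\cdot8^p(\delta/t)^p\,dt=O(\delta^2),
\]
and (b) follows.
\end{proof}

\subsection{Combining Experiments}
Averaging $\eps^{-2}$ experiments with $\delta=\eps$ would make the size proportional to $\eps^{-p-2}$. Instead we run many coarse experiments, and use a few fine ones to remove their bias.

\begin{proof}[Proof of Theorem~\ref{thm:sum}]
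Let $L=\lceil\log(C/\eps)\rceil$ for a sufficiently large constant $C$, and let $r=(p+2)/2$, so that $2<r<p$. We run one \emph{pilot} experiment and, for each $l=0,\dots,L$, a group of $N_l=\lceil2^{r(L-l)}\rceil$ experiments. All of them are independent, and the same experiments serve every vector and every $R$. The string $\sk_R(u)$ contains the $(R,\delta_0)$-table of $u$ in the pilot. For each experiment of group $l$ it contains the $(R,2^{-l})$-table and, if $l\ge1$, also the $(R,2^{-l+1})$-table.

Since $r<p$, we have $\sum_lN_l2^{lp}=O(2^{Lp})=O(\eps^{-p})$. Together with Lemma~\ref{lem:size} this gives (1). It also shows that there are $O(\eps^{-p})$ tables, with $O(\eps^{-p}R^{5p})$ entries in total.

The decoder takes $\lambda$ to be the outcome of the pilot (and outputs $0$ if $\lambda=0$). By Lemma~\ref{lem:experiment}(a), $\|z\|/\lambda\in[\frac17,4]$ with probability at least $9/10$. Condition on such a $\lambda$. Let $Z_0$ be the average of $\phi_\lambda(W_1)$ over group $0$. For $l\ge1$, let $Z_l$ be the average over group $l$ of
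\[
\phi_\lambda(W_{2^{-l}})-\phi_\lambda(W_{2^{-l+1}}).
\]
The two terms come from the same experiment, and thus approximate the same $\phi_\lambda(Y)$. By Lemma~\ref{lem:experiment}(b), their difference has second moment $O(4^{-l})$. Put $Z=\sum_{l=0}^LZ_l$. The expectations telescope, and $r>2$, so
\[
\E Z=\E\phi_\lambda(W_{2^{-L}})=\E\phi_\lambda(Y)\pm O(2^{-L}),
\qquad
\operatorname{Var}Z=O\Big(\sum_{l=0}^L4^{-l}2^{-r(L-l)}\Big)=O(4^{-L}).
\]
By Chebyshev's inequality, $|Z-\E\phi_\lambda(Y)|=O(2^{-L})$ with probability at least $9/10$.

By \eqref{eq:tails}, $\E\phi_\lambda(Y)=\psi(\|z\|/\lambda)$, where
\[
\psi(s)=1+\int_1^2\big(1-e^{-(s/t)^p}\big)\,dt.
\]
On $[\frac17,4]$ the derivative of $\psi$ lies between two positive constants. The decoder finds the multiple $\hat s$ of $2^{-L}$ in this range for which $\psi(\hat s)$ is closest to $Z$, using $O(1/\eps)$ precomputed values of $\psi$, and outputs $\lambda\hat s$. Then $|\hat s-\|z\|/\lambda|=O(2^{-L})$, and the output is $(1\pm\eps)\|z\|$ when $C$ is large enough. This proves (2). Property (3) follows from the counts of tables and entries above.
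\end{proof}

We will apply the theorem in the following form.

\begin{corollary}\label{cor:sum}
There are jointly distributed random maps $\SK_R$, $R\ge4$, such that $\SK_R(u)$ contains the scale of $u$ and has expected size $O((R/\eps)^p\log R)$ words, and the following holds. If $R_1,\dots,R_m$ are admissible for $z=u_1+\dots+u_m$, then from the numbers $R_j$ and the strings $\SK_{R_j}(u_j)$ a decoder obtains $(1\pm\eps)\|z\|$ with probability at least $1-n^{-3}$. If only the case $m=2$ is required, the size bound can be made to hold always.
\end{corollary}
\begin{proof}
Store the scale and $\Theta(\log n)$ independent copies of $\sk_R(u)$, and output the median of the estimates. A Chernoff bound gives the success probability. For $m=2$, replace any copy that is longer than $40$ times the bound in Theorem~\ref{thm:sum}(1) by the sketch of the zero vector. Each estimate is then still correct with probability at least $\frac45-\frac2{40}=\frac34$.
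\end{proof}

The decoder never uses the variables $\xi_i$ and $\theta_i$, so labels and oracles need not store them.

\section{Distance Labelings}
We now answer Question~\ref{q:labels}. To apply Corollary~\ref{cor:sum} to $x-y$, the two labels must refer to a common point that is not too far from $x$ and $y$. The next lemma supplies such points, with no dependence on the range of the distances.

\begin{lemma}\label{lem:hubs}
Let $S\subset\ell_p$ have at most $N$ points, where $N\ge2$. There are sets $H(x)\subseteq S$ of size $O(\log^2N)$, one for each $x\in S$, such that for all $x,y\in S$ some $h\in H(x)\cap H(y)$ satisfies
\[
\|x-h\|,\ \|y-h\|\le O(\sqrt{\log N})\cdot\|x-y\|.
\]
\end{lemma}
\begin{proof}
Write $B(x,\rho)$ for the closed ball in $S$. Order $S$ uniformly at random, and let $L(x)$ consist of the points that come first in $B(x,\rho)$ for some $\rho\ge0$. In particular $x\in L(x)$. If $S$ is listed by distance from $x$, each member of $L(x)$ precedes, in the random order, all points listed before it. For the $k$-th listed point this event has probability $1/k$, and these events are independent. By a Chernoff bound we may fix an order in which $|L(x)|=O(\log N)$ for all $x$.

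Call a number $\Delta=2^k$, $k\in\Z$, \emph{active} for $x$ if some $w\in L(x)$ has $\Delta<\|x-w\|\le3\Delta$. At most $2|L(x)|$ numbers are active for $x$. For each $\Delta$, Theorem~\ref{thm:partition} with $D=2\beta\Delta$ keeps any pair at distance at most $\Delta$ together with probability at least $1/2$. We may therefore fix $O(\log N)$ partitions into clusters of diameter at most $2\beta\Delta$, such that each such pair shares a cluster in one of them. Choose a representative in each cluster. Let $H(x)$ consist of $L(x)$ and, for each $\Delta$ active for $x$, the representatives of the clusters containing $x$ in these partitions.

If $x=y$, take $h=x$. Otherwise choose $\Delta$ with $\Delta/2<\|x-y\|\le\Delta$. If $\Delta$ is active for both points, take the representative of a common cluster. It is within distance $4\beta\|x-y\|$ of both. If $\Delta$ is not active for, say, $x$, let $h$ be the first point of $B(x,3\Delta)$. Then $h\in L(x)$, and so $\|x-h\|\le\Delta$. Hence $h\in B(y,2\Delta)\subseteq B(x,3\Delta)$. It follows that $h$ is also first in $B(y,2\Delta)$, and $h\in L(y)$. Both distances are at most $2\Delta<4\|x-y\|$.
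\end{proof}

We call the members of $H(x)$ the \emph{hubs} of $x$. The \emph{best} common hub of $x$ and $y$ is the one that minimizes the larger of the scales of $x-h$ and $y-h$, with ties broken by index. It minimizes $\max\{\|x-h\|,\|y-h\|\}$ up to a factor of $2$.

\begin{theorem}\label{thm:labels}
For every $p\in(2,\infty)$ and $\eps\in(0,1)$, every $n$-point set $X\subset\ell_p$ has a distance labeling with distortion $1+\eps$ and label size $O(\eps^{-p}\log^{p/2+2}n\cdot\log\log n)$. Moreover, for any ordering $x_1,\dots,x_n$ of $X$, the label of $x_j$ can be given size $O(\eps^{-p}\log^{p/2+2}j\cdot\log\log j)$, where $j$ is read as $4$ when $j<4$.
\end{theorem}
\begin{proof}
It suffices to prove the second statement. As in \cite{EFN18,FGK}, we use the prefixes $S_i=\{x_j:j\le2^{2^i}\}$ for $i\ge1$. Apply Lemma~\ref{lem:hubs} to $S_i$ with $N=2^{2^i}$. For $y\in X$, let $y'$ be a nearest point of $S_i$, and let $H_i(y)$ be the set of hubs of $y'$. Thus $|H_i(y)|=O(4^i)$.

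Let $x\in S_i$ and $y\in X\setminus\{x\}$. Then $\|y-y'\|\le\|x-y\|$ and $\|x-y'\|\le2\|x-y\|$. By the lemma, the best hub $h\in H_i(x)\cap H_i(y)$ is within distance $O(2^{i/2})\|x-y\|$ of both $x$ and $y$. For a suitable integer $R^{(i)}=O(2^{i/2})$, the pair $R^{(i)},R^{(i)}$ is therefore admissible for
\begin{equation}\label{eq:viahub}
x-y=(x-h)+(h-y).
\end{equation}

The \emph{$i$-th block} of a point $y$ lists, for every $h\in H_i(y)$, the index of $h$ and the sketches $\SK_{R^{(i)}}(y-h)$ and $\SK_{R^{(i)}}(h-y)$. We use the two-summand version of Corollary~\ref{cor:sum}, so a block takes $O(4^i\cdot\eps^{-p}2^{ip/2}\cdot i)$ words. Let $i(j)$ be the least $i\ge1$ with $x_j\in S_i$. The label of $x_j$ consists of $j$ and its blocks $1,\dots,i(j)$. Since $2^{i(j)}\le\max\{2,2\log j\}$, summing over the blocks gives the stated size.

Given the labels of $x_j$ and $x_{j'}$ with $j<j'$, the decoder looks at block $i(j)$, which both labels contain. It finds the best common hub and decodes the sum \eqref{eq:viahub}. The choice of hub does not depend on the randomness of the sketches. By a union bound, all pairs are estimated within $1\pm\eps$ with probability at least $1-1/n$, and we fix such an outcome.
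\end{proof}

Next we consider the power of $\log n$. In \emph{two-server private information retrieval} \cite{CGKS98}, two servers hold the same database $b\in\{0,1\}^m$. A user sends one query to each server and recovers $b_i$ from the two answers, while the distribution of each query is independent of $i$.

\begin{proposition}\label{prop:pir}
Suppose that, for all $n$, subsets of $\ell_p$ with at most $n$ points have labelings with distortion $t$ and labels of $\Lambda(n)$ bits. Then for all sufficiently large $k$ there is a two-server retrieval scheme for databases of $m=\Omega(k^{p/2}/t^p)$ bits, with queries of $O(k\log k)$ bits and answers of $\Lambda((2k)^k)$ bits.
\end{proposition}
\begin{proof}
Independent uniform vectors $s,s'\in\{\pm1\}^k$ satisfy $\E|\langle s,s'\rangle/k|^p=O(k^{-p/2})$ by Khintchine's inequality. Draw $2m$ such vectors, where $m$ is a small enough constant times $k^{p/2}/t^p$. By Markov's inequality, in some outcome we can keep $m$ of them, $s_1,\dots,s_m$, so that $\sum_{j\ne i}|\langle s_i,s_j\rangle/k|^p\le(10t)^{-p}$ for every $i$. Define $f_b:\Z_{2k}^k\to\ell_p^{2m}$ by
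\[
f_b(x)=\Big(b_j\cos\frac{\pi\langle s_j,x\rangle}k,\ b_j\sin\frac{\pi\langle s_j,x\rangle}k\Big)_{j=1}^m .
\]
The $j$-th pair of coordinates of $f_b(x+s_i)-f_b(x)$ has Euclidean length $2b_i$ if $j=i$, and at most $\pi|\langle s_i,s_j\rangle|/k$ otherwise. So $\|f_b(x+s_i)-f_b(x)\|$ is at least $\sqrt2$ if $b_i=1$, and at most $\pi/(10t)$ if $b_i=0$. Both servers compute the same labeling of the image of $f_b$. The user draws a uniform $x$, sends $x$ to one server and $x+s_i$ to the other, and receives the labels of the two images. Each query is uniform, and the decoded distance exceeds $1$ exactly when $b_i=1$.
\end{proof}

For constant $t$ and $\Lambda(n)=O(\log^cn)$ with $c\ge1$, the communication is $\tilde O(m^{2c/p})$. This is below $m^{1/3}$ when $c<p/6$. The proposition is not a lower bound on label size, since schemes with communication $m^{o(1)}$ do exist \cite{DG16}.

\section{Distance Oracles}
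In a labeling, every point carries its own copy of the expensive sketches. In an oracle a few points can hold them on behalf of the rest, and this removes all the extra logarithmic factors.

\begin{theorem}\label{thm:oracle}
For every $p\in(2,\infty)$ and $\eps\in(0,1)$, every $n$-point set $X\subset\ell_p$ has a distance oracle with distortion $1+\eps$, size $O(\eps^{-p}n\log n)$ bits, and query time $\eps^{-p}\log^{O(1)}n$.
\end{theorem}
\begin{proof}
Let $K=\lceil\log\log n\rceil$ and $M=8\cdot100^p$. Set $X_0=X$, and for $k<K$ form $X_{k+1}$ by keeping each point of $X_k$ independently with probability $1/M$.

\paragraph{Construction.}
For $k<K$ and $v\in X_k$, list $X_k$ by increasing distance from $v$, breaking ties by index. Let $\pi_k(v)$ be the first point of the list that belongs to $X_{k+1}$, and let $N_k(v)$ be the prefix of the list that ends at $\pi_k(v)$. If $X_{k+1}$ is empty, put $N_k(v)=X_k$. For $v\in X_K$, let $N_K(v)$ be the set of hubs of $v$ given by Lemma~\ref{lem:hubs} for $S=X_K$ and $N=n$. In all cases $v\in N_k(v)$.

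Let $R^{(k)}=16c\cdot96^k$, for an integer constant $c$ specified below. For every $k\le K$, $v\in X_k$ and $w\in N_k(v)$, the oracle stores a record with the indices of $v$ and $w$ and the sketches $\SK_{R^{(k)}}(v-w)$ and $\SK_{R^{(k)}}(w-v)$. It also stores each $\pi_k(v)$ and a sorted directory of the records. The sketches are drawn independently of the sets $X_k$ and $N_k(v)$.

\paragraph{Queries.}
Given $x\ne y$, set $x_0=x$ and $y_0=y$. For $k=0,1,\dots$, we have $x_k,y_k\in X_k$ and proceed as follows.
\begin{itemize}
\item If $k=K$, let $x_{k+1}=y_{k+1}$ be the best common hub of $x_k$ and $y_k$, and stop.
\item If $k<K$ and one of $x_k,y_k$ lies in $N_k(x_k)\cap N_k(y_k)$, let $x_{k+1}=y_{k+1}$ be that point, and stop.
\item Otherwise, let $x_{k+1}=\pi_k(x_k)$ and $y_{k+1}=\pi_k(y_k)$, and continue.
\end{itemize}
In the third case $y_k\notin N_k(x_k)$, so $\pi_k(x_k)$ exists and is no farther from $x_k$ than $y_k$ is. The same holds with the roles exchanged. Thus for $k<K$ each of the two moves has length at most $\|x_k-y_k\|$, and by induction $\|x_k-y_k\|\le3^k\|x-y\|$. For $k=K$ the moves have length $O(\sqrt{\log n})\cdot3^K\|x-y\|$, and $\log n\le2^K$. We can therefore choose $c$ so that, for every $k$, both moves of step $k$ have length at most $c\,6^k\|x-y\|$.

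Put $u_{2k+1}=x_k-x_{k+1}$ and $u_{2k+2}=y_{k+1}-y_k$ for each step $k$ that is performed. The two walks end at the same point, so these vectors sum to $x-y$. The oracle holds their sketches with parameters $R_{2k+1}=R_{2k+2}=R^{(k)}=4^{2k+2}\cdot c\,6^k$, which are admissible. By Corollary~\ref{cor:sum}, the decoder returns $(1\pm\eps)\|x-y\|$ with probability at least $1-n^{-3}$. The walk takes polylogarithmic time. Since $R^{(K)}=\log^{O(1)}n$, decoding takes time $\eps^{-p}\log^{O(1)}n$ in addition to reading the sketches.

To bound the reading time in the worst case, we use one more truncation. Replace a copy of $\sk_{R^{(k)}}$ by the sketch of the zero vector if it exceeds $80\cdot2^k$ times the bound in Theorem~\ref{thm:sum}(1). An estimate is affected with probability at most $\sum_k2/(80\cdot2^k)\le1/20$, so the proof of Corollary~\ref{cor:sum} still applies. Every stored sketch now has $\eps^{-p}\log^{O(1)}n$ bits.

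\paragraph{Size.}
A record of level $k$ has expected size $O(\eps^{-p}96^{kp}(k+1))=O(\eps^{-p}100^{kp})$ words. We have $\E|X_k|=nM^{-k}$. For $k<K$, conditioned on $X_k$, each $|N_k(v)|$ is dominated by a geometric variable of mean $M$. Also $|N_K(v)|=O(\log^2n)=O(4^K)$. The expected size of the oracle, in words, is thus
\[
\sum_{k=0}^KnM^{-k}\cdot O(4^k)\cdot O(\eps^{-p}100^{kp})=O(\eps^{-p}n)\sum_{k=0}^K2^{-k}=O(\eps^{-p}n).
\]
With probability at least $1/2$ the size is at most twice its expectation, and with probability at least $1-1/n$ all queries are answered correctly. We fix an outcome with both properties.
\end{proof}

The size in Theorem~\ref{thm:oracle} cannot be improved, even when all distances lie in $[1,2]$.

\begin{theorem}\label{thm:lower}
Let $p\in(2,\infty)$ and $n^{-1/(2p)}\le\eps\le1/(4p)$. Distance oracles with distortion $1+\eps$ for $n$-point subsets of $\ell_p$ require $\Omega(\eps^{-p}n\log n)$ bits. Consequently, distance labelings with distortion $1+\eps$ require labels of $\Omega(\eps^{-p}\log n)$ bits.
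\end{theorem}
\begin{proof}
Let $N=\lfloor n/2\rfloor$ and $k=\lfloor(4p\eps)^{-p}\rfloor$, so that $1\le k\le\sqrt N$ and $k=\Omega(\eps^{-p})$. Given $k$-element sets $S_1,\dots,S_N\subseteq[N]$, take the unit vectors $e_1,\dots,e_N$ and the points
\[
v_a=e_{N+a}+k^{-1/p}\sum_{i\in S_a}e_i,\qquad a\in[N].
\]
If $n$ is odd, add $e_{2N+1}$. For $i\in[N]\setminus S_a$ we have $\|e_i-v_a\|^p=3$. For $i\in S_a$,
\[
\|e_i-v_a\|^p=1+\frac{k-1}k+(1-k^{-1/p})^p\le3-k^{-1/p}.
\]
The ratio of the two distances is at least $(1-k^{-1/p}/3)^{-1/p}\ge1+k^{-1/p}/(3p)>1+\eps$. Hence the oracle determines $S_1,\dots,S_N$. There are $\binom Nk^N\ge N^{kN/2}$ choices for these sets, so some oracle has $\Omega(kN\log N)$ bits. The bound for labels follows by concatenating them.
\end{proof}

\section{Nearest Neighbor Search}\label{sec:ann}
A crude nearest neighbor of a query serves as a common hub for the query and every data point. The sketch of the query relative to this hub has only $O(\eps^{-p}\log n)$ bits. As in \cite{IM98,KOR00}, we can then prepare an answer for every possible sketch.

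\begin{theorem}\label{thm:ann}
For every $p\in(2,\infty)$ and $\eps\in(0,1)$, every $n$-point set $X\subset\ell_p^d$ has a randomized data structure with space and preprocessing time $n^{O(\eps^{-p})}d^{O(1)}$ and query time $\eps^{-p}(d\log n)^{O(1)}$ that, for each query $y\in\ell_p^d$, returns with probability at least $2/3$ a point $x\in X$ with $\|y-x\|\le(1+\eps)\min_{x'\in X}\|y-x'\|$.
\end{theorem}
\begin{proof}
Build the data structure of Theorem~\ref{thm:BG}, with approximation factor $c$. Independently, draw and store the two-summand sketch $\SK_R$ of Corollary~\ref{cor:sum}, with $R=\lceil16(c+1)\rceil$ and accuracy $\eps/3$.

Call an integer $s$ \emph{relevant} for $h\in X$ if $\eps2^{s-1}\le\|x-h\|\le2^{s+2}$ for some $x\in X$. Each $h$ has $O(n\log(2/\eps))$ relevant integers, which we store in sorted order. For every $h$, every $s$ relevant for $h$, and every possible sketch $\omega$ with scale $s$, run the decoder on $\omega$ and $\SK_R(h-x)$ for all $x\in X$. Record a point $x$ with the smallest output. There are $n^{O(\eps^{-p})}$ triples $(h,s,\omega)$, which gives the bounds on space and preprocessing time.

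On a query $y$, obtain a point $h$ from Theorem~\ref{thm:BG} and compute $\rho=\|y-h\|$. If $\rho=0$, or if the scale $s$ of $y-h$ is not relevant for $h$, return $h$. Otherwise compute $\omega=\SK_R(y-h)$, in time $O(\eps^{-p}d\log n)$, and return the point recorded for $(h,s,\omega)$.

Assume $\rho>0$. If $s$ is not relevant, then every $x\in X$ has $\|x-h\|<\eps\rho/2$ or $\|x-h\|>2\rho$. In both cases $\|y-x\|\ge(1-\eps/2)\rho\ge\rho/(1+\eps)$, so $h$ is a valid answer.

Now let $s$ be relevant. With probability at least $9/10$, all $x\in X$ satisfy $\|y-h\|\le c\|y-x\|$, and hence also $\|h-x\|\le(c+1)\|y-x\|$. Then $R,R$ is admissible for each of the $n$ sums $y-x=(y-h)+(h-x)$. The sketch is independent of $h$, so all $n$ norms are estimated within $1\pm\eps/3$ with probability at least $1-n^{-2}$. In that event the recorded point is a nearest neighbor up to a factor $(1+\eps/3)/(1-\eps/3)\le1+\eps$.
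\end{proof}

\section{Conclusions and Open Questions}
For all three of our questions, $\ell_p$ with fixed $p<\infty$ behaves like $\ell_2$ rather than like $\ell_\infty$. Labels have polylogarithmic size and can be prioritized (Question~\ref{q:labels}). The optimal oracle has $\Theta(\eps^{-p}n\log n)$ bits (Question~\ref{q:oracle}). Nearest neighbors can be approximated within $1+\eps$ in polynomial space (Question~\ref{q:ann}). Passing $p=2$ makes oblivious sketches polynomially large, but in the size of an oracle it only turns $\eps^{-2}$ into $\eps^{-p}$.

We end with some problems that remain.
\begin{enumerate}
\item For fixed $\eps$, the optimal label length lies between $\Omega(\log n)$ and $\tilde O(\log^{p/2+3}n)$ bits. Must the exponent grow with $p$? By Theorem~\ref{thm:oracle}, counting metrics cannot improve the lower bound. By Proposition~\ref{prop:pir}, a bounded exponent would yield two-server retrieval with communication $m^{\gamma}$ for every $\gamma>0$.
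\item Can an oracle of optimal size have query time $O(\eps^{-p}\log n)$?
\item Do $n$-point subsets of the Schatten classes $S_p$, for $p<\infty$, have labels of polylogarithmic size with constant distortion? Our sketch relies on coordinates and does not apply to them.
\end{enumerate}

\end{document}
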